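\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\SWbb}{\mathbb{SW}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}

\title[Stabilized 4-manifolds and finite type]{The moduli space of a sufficiently stabilized simply-connected 4-manifold is never of finite type}
\author{Claude}
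\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any simply-connected closed smooth $4$-manifold, and put $X_n=X\#nS^2\times S^2$. We prove that the finiteness theorems for diffeomorphism groups known in high dimensions fail for $X_n$ as soon as $n$ is large. The mapping class group of $X_n$ is not finitely presented whenever $b^+(X_n)$ or $b^-(X_n)$ is even. This includes the connected sum of any large even number of copies of $S^2\times S^2$. Without any parity condition, $H_k(B\Diff(X_n);\Z/2)$ is infinite-dimensional for all but finitely many even $k$, and $B\Diff(X_n)$ has no CW model with finite $4$-skeleton. The proofs use characteristic classes that count the parameters at which the Seiberg--Witten equations for several spin$^c$ structures can be solved simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

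The mapping class group $\pi_0(\Diff(X))$ of a simply-connected closed manifold of dimension at least $6$ is finitely presented, by a theorem of Sullivan \cite{Sul}. If the dimension is also even, the moduli space $B\Diff(X)$ has finitely generated homology in every degree \cite{Kup,BKK}. Konno \cite{Kon} and Baraglia \cite{Bar1} showed that both statements can fail in dimension $4$. Their examples are stabilizations of elliptic surfaces, and their method needs characteristic vectors of square zero. This leaves open whether the failure is exceptional or typical.

We show that it is typical: finiteness fails for \emph{every} simply-connected $4$-manifold once it has been stabilized often enough. Our $4$-manifolds are smooth, closed and oriented, and we write
\[
S=S^2\times S^2,\qquad X_n=X\#nS,\qquad \F=\Z/2 .
\]

\begin{thm}\label{thm:mcg}
Let $X$ be a simply-connected $4$-manifold. For all sufficiently large $n$ such that $b^+(X_n)$ or $b^-(X_n)$ is even, the group $\pi_0(\Diff(X_n))$ is not finitely presented.
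\end{thm}

The parity condition holds for every $n$ if the signature of $X$ is odd, and for every second $n$ otherwise. For $X=S^4$, the theorem says that the mapping class group of $\#nS^2\times S^2$ is not finitely presented when $n$ is large and even. It is a smooth phenomenon: $\pi_0(\Homeo(X_n))$ is the isometry group of the intersection form \cite{Qui,GGHKP}, which is finitely presented.

For the homology of the moduli space no parity condition is needed, and a single manifold has infinitely generated homology in infinitely many degrees.

\begin{thm}\label{thm:homology}
Let $X$ be a simply-connected $4$-manifold. For all sufficiently large $n$, the vector space $H_k(B\Diff(X_n);\F)$ is infinite-dimensional for all but finitely many even $k$. If $b^+(X_n)$ or $b^-(X_n)$ is even, this holds for all but finitely many $k$. In either case $H_k(B\Diff(X_n);\Z)$ is not finitely generated for infinitely many $k$.
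\end{thm}

The set of exceptional degrees in Theorem~\ref{thm:homology} depends on $n$. After passing to a finite cover, infinite generation appears in a degree that depends neither on $n$ nor on $X$.

\begin{thm}\label{thm:cover}
Let $X$ be a simply-connected $4$-manifold. For all sufficiently large $n$, there is a finite covering space $B'$ of $B\Diff(X_n)$ such that $H_2(B';\F)$ or $H_4(B';\F)$ is infinite-dimensional. In particular, $B\Diff(X_n)$ is not homotopy equivalent to a CW complex with finite $4$-skeleton.
\end{thm}

For many manifolds one stabilization is enough. A space is \emph{of finite type} if it has a CW model with finitely many cells in each dimension. A \emph{nucleus} is a regular neighborhood of a cusp fiber and a section in an elliptic surface $E(a)$.

\begin{thm}\label{thm:one}
Let $M$ be a simply-connected symplectic $4$-manifold with $b^+(M)\geq2$ and non-zero canonical class, which contains a nucleus. Then $\pi_0(\Diff(M\#S))$ is not finitely presented, and $B\Diff(M\#jS)$ is not of finite type for any $j\geq1$.
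\end{thm}

For example, the blow-ups of $E(p/2)$ dissolve after one stabilization \cite{Gom91}. Hence the mapping class group of $p\CP^2\#q\overline{\CP}^2$ is not finitely presented for all even $p\geq4$ and all $q>5p$.

\subsection{Related results}

\begin{rmk}[Earlier examples]
Konno \cite{Kon} proved that $H_k(B\Diff(E(a)\#kS);\Z)$ is not finitely generated for $a\geq2$ and $k\geq1$. Baraglia \cite{Bar1} independently treated $k=1$ for odd $a$, and later found non-finitely generated mapping class groups for manifolds with odd $b^+$ \cite{Bar2}. These proofs separate infinitely many invariants by the divisibility of a single first Chern class, whose square must then be zero. The signature is therefore divisible by $8$, and the degree is tied to $2\chi+3\sigma$. See Section~\ref{sec:single}, and \cite{Survey} for a survey.
\end{rmk}

\begin{rmk}[Torelli groups and homotopy groups]
Ruberman \cite{Rub99} found infinitely generated Torelli groups. Auckly and Ruberman \cite{AR} found infinitely generated homotopy groups of $\Diff$, for suitable stabilizations of any simply-connected $4$-manifold. Such results concern infinite covers of $B\Diff$, so they do not obstruct finite presentation or finite type: the group $\pi_2(S^1\vee S^2)$ is also infinitely generated.
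\end{rmk}

\begin{rmk}[Stabilization]
If one fixes a disk and passes to the colimit over $n$, the homology of the moduli space of $X_n$ becomes that of an infinite loop space, and is finitely generated in every degree \cite{GRW}. Konno and Lin \cite{KL} showed that homological stability fails. By Theorem~\ref{thm:homology}, the moduli spaces $B\Diff(X_n)$ do not even share the finite generation of the limit, however large $n$ is.
\end{rmk}

\begin{rmk}[What is not proved]
We do not decide whether the groups in Theorem~\ref{thm:mcg} are finitely generated, or whether the parity condition there is necessary. The questions in \cite{Kon} about the topological and formally smooth moduli spaces are not answered here.
\end{rmk}

\subsection{Scheme of the proof}

Suppose that $X=M\#S$. Following Ruberman \cite{Rub98}, consider the diffeomorphism that reflects both factors of $S$. Each mod $2$ basic class $c$ of $M$ gives a degree one Seiberg--Witten class $SW_c$ which detects this diffeomorphism. In general the classes $c$ of the relevant formal dimension form only finitely many $\Diff(X)$-orbits, and the method of \cite{Kon,Bar1} gives nothing infinite.

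However, \emph{pairs} $c,c'$ form infinitely many orbits, since the divisibility of $c-c'$ is unbounded. We therefore use the cup products $SW_c\cup SW_{c'}$. They can be evaluated because the reflection has order two in the mapping class group, so that its mapping torus extends to a family over $\RP^2$. Knot surgery on $M$ pulls the basic classes arbitrarily far apart without changing $X$. The mechanism resembles Cornulier's theorem \cite{Cor} that a permutational wreath product can be finitely presented only if there are finitely many orbits of pairs.

Summing over a whole orbit of pairs may give zero mod $2$. For Theorems~\ref{thm:mcg}, \ref{thm:cover} and \ref{thm:one} we avoid this by passing to a subgroup of finite index. For Theorem~\ref{thm:homology} we multiply the classes $SW_c$ over \emph{all} invariant basic classes, and evaluate the product on a family over $\RP^\infty$ given by an involution.

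The classes $SW_c$ come from \cite{Kon21}, and their organization modulo charge conjugation comes from \cite{KL,Kon}. Families over $\RP^2$ were used for a different purpose in \cite{KMT}. Our construction of manifolds that dissolve follows \cite{HKW,KL}.

\subsection{Structure of the paper}

Section~\ref{sec:classes} constructs the manifolds and the families. It ends with the general Theorem~\ref{thm:general} and the deduction of the results above. The characteristic classes are defined in Section~\ref{sec:char} and evaluated in Section~\ref{sec:compute}. Section~\ref{sec:addenda} contains a comment on the method and some questions.

\section{Construction of homology classes}\label{sec:classes}

\subsection{Knot surgery and mod 2 basic classes}

On a simply-connected $4$-manifold $M$ we identify spin$^c$ structures with characteristic elements $c\in H^2(M;\Z)$, and $H_2$ with $H^2$. The formal dimension of $c$ is
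\[
d(c)=\tfrac14\bigl(c^2-2\chi(M)-3\sigma(M)\bigr).
\]
When $b^+(M)\geq2$, let $\calB(M)$ be the set of $c$ such that $d(c)=0$ and $SW(M,c)$ is odd. This set is finite and invariant under $c\mapsto-c$. If $M$ is symplectic, it contains the canonical class \cite{Tau}.

\begin{assum}\label{assum}
The $4$-manifold $M$ is simply-connected, $b^+(M)\geq2$, the set $\calB(M)$ has a non-zero element, and $M$ contains a nucleus.
\end{assum}

A regular fiber of the nucleus has a dual sphere. Its complement is therefore simply-connected, and its class $F$ is primitive. For each $g\geq1$ choose a knot with Alexander polynomial $t^g-1+t^{-g}$, and let $M_g$ be the result of knot surgery along the fiber. We use two known facts.

\begin{lem}\label{lem:knot}
Let $M$ be simply-connected with $b^+(M)\geq2$, and suppose that it contains a nucleus.
\begin{itemize}
\item[(i)] \textup{(Fintushel--Stern \cite{FS})} The manifold $M_g$ is simply-connected, and there is a natural isometry $H^2(M_g;\Z)\cong H^2(M;\Z)$. For large $g$, the elements of $\calB(M_g)$ are the pairwise distinct classes
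\[
b+2g\epsilon F,\qquad b\in\calB(M),\quad \epsilon\in\{-1,0,1\}.
\]
\item[(ii)] \textup{(Akbulut \cite{Akb}; see also \cite{Bay})} There is an orientation-preserving diffeomorphism $M_g\#S\cong M\#S$.
\end{itemize}
\end{lem}

Part (i) is the mod $2$ reduction of the formula $\mathcal{SW}_{M_g}=\mathcal{SW}_M\cdot(t^g-1+t^{-g})$, where $t$ stands for $2F$. No terms cancel when $g$ is large.

\subsection{Symplectic manifolds in a given stable class}

Put $\chi_h=(\chi+\sigma)/4$, so that $b^+=2\chi_h-1$ for a simply-connected manifold. By a \emph{block} we mean a simply-connected spin symplectic $4$-manifold together with some disjoint symplectic tori of square zero, called \emph{ports}, whose union has simply-connected complement.

After rescaling, two blocks can be summed symplectically along a port of each, and the gluing can be chosen to match the spin structures \cite{Gom95}. The sum is a block whose ports are the unused ones. Both $\sigma$ and $\chi_h$ are additive under this operation. We start from two known blocks:
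\begin{itemize}
\item the $K3$ surface, with three ports that are fibers of three disjoint nuclei \cite{GM,Gom95};
\item a block $P$ of positive signature with one port, constructed by J.~Park \cite{Park}.
\end{itemize}

\begin{lem}\label{lem:blocks}
\begin{itemize}
\item[(i)] There are blocks $Q_1$ and $Q_2$ of signature zero, with at least two and at least four ports respectively, such that $\chi_h(Q_2)=4\chi_h(Q_1)+1$.
\item[(ii)] For each $\sigma_0\in16\Z$ there is a block $A$ of signature $\sigma_0$ which has a port, and contains a nucleus disjoint from that port. The parity of $\chi_h(A)$ can be prescribed.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $\sigma(P)=16s$. The sum $Q_1$ of $P$ with a chain of $s$ copies of $K3$ has signature zero and $s+1$ ports.

Let $a_1,b_1,a_2,b_2$ be the standard curves on the surface $\Sigma_2$ of genus two. The four tori
\[
a_1\times a_1,\qquad b_1\times a_2,\qquad a_2\times b_1,\qquad b_2\times b_2
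\]
in $\Sigma_2\times\Sigma_2$ are disjoint, Lagrangian, and independent in homology. They become symplectic after a perturbation of the symplectic form \cite{Gom95}. Choose a spin structure on $\Sigma_2\times\Sigma_2$, and sum it with a copy of $Q_1$ along each torus, matching spin structures. Call the result $Q_2$.

The complement of all ports in $Q_1$ is simply-connected. So each sum kills the meridian and the fundamental group of the corresponding torus. The four tori normally generate $\pi_1(\Sigma_2\times\Sigma_2)$, and hence $Q_2$ is a block with $4s$ ports. Finally, $\Sigma_2\times\Sigma_2$ has $\sigma=0$ and $\chi_h=1$.

(ii) Write $\sigma_0=p\,\sigma(P)-16l$ with $p\geq0$ and $l\geq1$. A long chain of copies of $Q_2$ has arbitrarily many ports. Attach $p$ copies of $P$ and $l$ copies of $K3$ to it. An unused nucleus of a $K3$ summand is disjoint from the remaining ports of the chain. Adding one more $Q_2$ changes the parity of $\chi_h$.
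\end{proof}

The next lemma is due to Mandelbaum \cite{Man} and Gompf \cite{Gom91}. We recall the short proof.

\begin{lem}\label{lem:dissolve}
If $Y$ is a sum of two blocks $V$ and $W$ as above, then $Y\#S\cong V\#W\#2S$.
\end{lem}

\begin{proof}
Attaching $T^2\times D^2\times[0,1]$ to $(V\sqcup W)\times[0,1]$ gives a spin cobordism from $V\sqcup W$ to $Y$. It has one $1$-handle, two $2$-handles and one $3$-handle. Consider the level just below the $3$-handle. It is obtained from $V\#W$ by surgery on two circles, and from $Y$ by surgery on one circle. Both manifolds are simply-connected and the level is spin. So the level is diffeomorphic to $V\#W\#2S$ and to $Y\#S$.
\end{proof}

We also use Wall's theorem \cite{Wall}. Two simply-connected $4$-manifolds with the same signature and the same type (even or odd) become diffeomorphic after each is summed with a suitable number of copies of $S$.

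\begin{pro}\label{pro:geography}
Let $X$ be simply-connected. For all sufficiently large $n$ with $b^+(X_n)$ even, there is a manifold $M$ satisfying Assumption~\ref{assum} such that $M\#S\cong X_n$.
\end{pro}

\begin{proof}
If $X$ is spin, put $\sigma_0=\sigma(X)$. Otherwise choose $\sigma_0\in16\Z$ with $\sigma_0>\sigma(X)$. Put $e=\sigma_0-\sigma(X)$, and take $A$ from Lemma~\ref{lem:blocks}. Then $A'=A\#e\overline{\CP}^2$ has the same signature and type as $X$.

Let $M$ be obtained by summing $A$ with a chain of $u$ copies of $Q_1$ and $v$ copies of $Q_2$, and then blowing up $e$ times away from the nucleus. Repeated use of Lemma~\ref{lem:dissolve} gives
\[
M\#S\cong A'\#uQ_1\#vQ_2\#(u+v+1)S .
\]
By Wall's theorem there is a number $w$ such that $Q_1\#wS$ and $Q_2\#wS$ are sums of copies of $S$, and $A'\#wS$ is a stabilization of $X$. If $u+v\geq w$, we can apply this to the summands one at a time, and find that $M\#S$ is a stabilization of $X$.

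We have $b^+(M\#S)=2\bigl(\chi_h(A)+u\chi_h(Q_1)+v\chi_h(Q_2)\bigr)$. This takes every large even value, because $\chi_h(Q_1)$ and $\chi_h(Q_2)$ are positive and coprime. The manifold $M$ is symplectic and contains a nucleus. Its canonical class has square $8\chi_h(M)+\sigma(X)$, which is non-zero for large $u+v$.
\end{proof}

\begin{pro}\label{pro:involution}
Let $X$ be simply-connected and let $m_0\in\{0,2\}$. There is a simply-connected $4$-manifold $M$ with $b^+(M)\geq2$, of the same signature and type as $X$, with an orientation-preserving smooth involution $\tau$ such that:
\begin{itemize}
\item[(i)] the fixed set of $\tau$ has a two-dimensional component;
\item[(ii)] $\tau$ fixes some element of $\calB(M)$;
\item[(iii)] $\tau$ exchanges two disjoint nuclei in $M$;
\item[(iv)] the $(-1)$-eigenspace of $\tau$ on an invariant maximal positive subspace $H^+(M)$ has dimension $m=(b^+(M)+1)/2$, and $m\equiv m_0 \pmod 4$.
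\end{itemize}
\end{pro}

\begin{proof}
Choose $\sigma_0$ and $e$ as in the previous proof, and choose $a\in\{1,2\}$ with $\sigma_0+16a\in32\Z$. The surface $E(2a)$ is a double cover of $E(a)$ branched along two regular fibers. Give it a K\"ahler form invariant under the covering involution $\tau$.

Take a block $A$ of signature $(\sigma_0+16a)/2$ from Lemma~\ref{lem:blocks}. Sum $E(2a)$ with $A$ along a regular fiber that is not fixed by $\tau$, matching spin structures. Perform the $\tau$-image of this operation along the image fiber. The result $M_0$ is simply-connected and spin, has signature $\sigma_0$, and carries a symplectic involution $\tau$. We have $\chi_h(M_0)=2\chi_h(A)+2a$, and we choose the parity of $\chi_h(A)$ so that this is $m_0$ modulo $4$.

The fixed set of $\tau$ consists of two tori of square zero. Let $t^\pm$ be the traces of $\tau$ on $H^\pm(M_0)$. The Lefschetz formula gives $2+t^++t^-=0$, and the $G$-signature theorem gives $t^+=t^-$. Hence $t^+=-1$, and the $(-1)$-eigenspace on $H^+$ has dimension $(b^++1)/2=\chi_h(M_0)$.

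Let $M$ be the equivariant symplectic blow-up of $M_0$ at $e$ points of the fixed tori. This does not affect $H^+$. The canonical class gives (ii), and the nuclei in the two copies of $A$ give (iii).
\end{proof}

\subsection{Families over projective spaces}\label{sec:families}

Fix $j\geq1$. We construct two kinds of oriented bundles with fiber $M\#jS$. In both cases we use Lemma~\ref{lem:knot}(ii) to identify $M_g\#jS$ with $M\#jS$.

\smallskip
\noindent\emph{Families of type I.}
Let $M$ satisfy Assumption~\ref{assum}. Let $L\to\RP^2$ be the tautological line bundle, and put $V_1=T\RP^2$ and $V_2=\R\oplus L$. Both $V_1$ and $V_2$ have orientation bundle $L$, and $V_1\oplus V_2\cong L^{\oplus4}$ is trivial.

The fiber product of the sphere bundles of $V_1\oplus\R$ and $V_2\oplus\R$ is an oriented $S$-bundle over $\RP^2$. Its monodromy acts by $-1$ on $H^2(S;\Z)$. The section given by the two north poles has normal bundle $V_1\oplus V_2$, which is trivial. The spheres $S^2\times\{\text{south pole}\}$ and $\{\text{south pole}\}\times S^2$ form subbundles disjoint from this section.

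Pull this bundle back to $B=(\RP^2)^j$ by each of the $j$ projections. Sum the $j$ resulting bundles fiberwise with $M_g\times B$, at $j$ points of a small ball in $M_g$. Denote the result by
\[
E_g\longrightarrow(\RP^2)^j ,
\]
and let $x_1,\dots,x_j$ be the standard generators of $H^1(B;\F)$.

\smallskip
\noindent\emph{Families of type II.}
Let $(M,\tau)$ be as in Proposition~\ref{pro:involution}. In this case $M_g$ denotes the result of the same knot surgery in both nuclei, performed so that $\tau$ extends to $M_g$. Lemma~\ref{lem:knot} applies to the two surgeries in turn.

The product of two reflections of $S^2$ is an involution of $S$ that fixes a torus. It preserves the spheres $S^2\times\{p\}$ and $\{p\}\times S^2$ for $p$ on the equator. Using a fixed point off these spheres, form the equivariant sum of $M_g$ with $j$ copies of $S$, at $j$ nearby points of a fixed surface of $\tau$. The Borel construction of the resulting involution is a bundle
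\[
E'_g\longrightarrow\RP^\infty .
\]
Let $x$ generate $H^1(\RP^\infty;\F)$, and put $x_1=\dots=x_j=x$ in this case.

\smallskip
Both types have finite monodromy on $H^2$, and have the following two properties.
\begin{itemize}
\item[(F1)] The family is the fiberwise sum of a bundle with fiber $M_g$ and a bundle $E_N$ with fiber $N=jS$, and $w_j(H^+(E_N))=x_1\cdots x_j$.
\item[(F2)] The $2j$ \emph{coordinate spheres} described above form subbundles. Each has a tubular neighborhood with fiber $S^2\times D^2$ and structure group $O(3)\times O(2)$. Their classes form a basis of $H_2(N;\Z)$.
\end{itemize}
Here $H^+(-)$ denotes the vector bundle of maximal positive subspaces of the fiberwise second cohomology.

The following theorem contains all our results. It is proved in Section~\ref{sec:compute}.

\begin{thm}\label{thm:general}
Let $j\geq1$ and $X=M\#jS$.
\begin{itemize}
\item[(I)] Suppose that $M$ satisfies Assumption~\ref{assum}. There are an open subgroup $G\subset\Diff^+(X)$ of finite index and an infinite set of $g$ for which $E_g$ has structure group $G$, such that the classes $[E_g]\in H_{2j}(BG;\F)$ are linearly independent. If $j=1$, their images in $H_2(\pi_0(G);\F)$ are also linearly independent.
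\item[(II)] Suppose that $(M,\tau)$ is as in Proposition~\ref{pro:involution}. There are an integer $r\geq1$, an infinite set of $g$, and classes $\theta_g\in H^{jr}(B\Diff^+(X);\F)$, such that for $g,g'$ in this set
\[
\theta_g(E'_{g'})=\delta_{gg'}\,x^{jr}\in H^{jr}(\RP^\infty;\F).
\]
\end{itemize}
\end{thm}

\begin{proof}[Proofs of Theorems~\ref{thm:mcg}, \ref{thm:cover} and \ref{thm:one}]
A subgroup of finite index in a finitely presented group is finitely presented, and so has finite-dimensional $H_2(-;\F)$. Likewise, a finite cover of a CW complex with finite $k$-skeleton has finite-dimensional homology in degrees at most $k$. Thus Theorem~\ref{thm:one} follows from (I).

Theorem~\ref{thm:mcg} follows from (I) with $j=1$ and Proposition~\ref{pro:geography}, after reversing the orientation of $X$ if necessary. For Theorem~\ref{thm:cover}, take $j=1$ if $b^+(X_n)$ is even. If $b^+(X_n)$ is odd, apply Proposition~\ref{pro:geography} to $X_{n-1}$ and take $j=2$.
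\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Fix one pair $(M,\tau)$ for each of the two values of $m_0$. By Wall's theorem, for large $n$ and for either pair, we have $X_n\cong M\#jS$ with $j=b^+(X_n)-b^+(M)\geq1$. The total Stiefel--Whitney class of $H^+(E'_g)$ is $(1+x)^{j+m}$, and
\[
j+m=b^+(X_n)+1-m .
\]

If $b^+(X_n)$ is even, then $j+m$ is odd and $w_1(H^+(E'_g))=x$. By (II), the classes $\theta_g\cup w_1(H^+)^l$ are linearly independent for each $l\geq0$. This covers every degree $k\geq jr$.

If $b^+(X_n)$ is odd, then $j$ is even, and we use the pair for which $j+m\equiv2\pmod4$. Then $w_2(H^+(E'_g))=x^2$, and the classes $\theta_g\cup w_2(H^+)^l$ cover every even degree $k\geq jr$.

This proves the assertions for $\Diff^+(X_n)$; when $b^-(X_n)$ is even, we reverse the orientation. The index of $\Diff^+(X_n)$ in $\Diff(X_n)$ is at most two, so the Gysin sequence gives
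\[
\dim H_k(B\Diff^+(X_n);\F)\leq2\dim H_k(B\Diff(X_n);\F).
\]
The statement about integral homology follows from the universal coefficient theorem.
\end{proof}

\section{Characteristic classes from simultaneous solutions}\label{sec:char}

\subsection{Output}

Let $j\geq1$, and let $X$ be simply-connected with $b^+(X)\geq j+2$. Put
\[
\calS=\{c\in H^2(X;\Z)\mid c\text{ is characteristic},\ c\neq0,\ d(c)=-j\}/\pm1 .
\]
Let $G\subset\Diff^+(X)$ be an open subgroup, and let $\calO$ be a $G$-invariant collection of $r$-element subsets of $\calS$. We shall define a class
\[
\SWbb(\calO)\in H^{jr}(BG;\F).
\]
Informally, it is the sum over $\Sigma\in\calO$ of the products $\prod_{[c]\in\Sigma}SW_c$. For $r=1$ it is the half-total class of \cite{KL,Kon}. For $r>1$ the monodromy may permute the factors, so we define the class directly by a count.

\subsection{Construction of the characteristic classes}

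Let $E\to B$ be a smooth $X$-bundle with structure group $G$ over a compact manifold. Let $\hat B\to B$ be the covering whose fiber over $b$ consists of the non-zero characteristic classes $c$ on $E_b$ with $d(c)=-j$. The involution $c\mapsto-c$ is free, and the quotient $\bar B$ is a covering of $B$ with fiber $\calS$.

By \emph{data} we mean a smooth choice, for $(b,c)\in\hat B$, of a metric $h(b,c)$ on $E_b$ and an imaginary self-dual form $\mu(b,c)$, such that
\[
h(b,-c)=h(b,c),\qquad \mu(b,-c)=-\mu(b,c).
\]
We require that, outside a compact subset of $\hat B$, the metric depends only on $b$ and $|\mu|\leq1$. Any two choices of data are joined by a path of data.

At $(b,c)$ consider the Seiberg--Witten equations
\begin{equation}\label{eq:SW}
F_A^+=q(\Phi)+\mu(b,c),\qquad D_A\Phi=0,
\end{equation}
where $A$ is a connection on the determinant line and $q$ is the usual quadratic map. Charge conjugation identifies the moduli spaces at $(b,c)$ and $(b,-c)$. The moduli spaces therefore assemble into a space $\calM\to\bar B$. As in \cite{Kon21}, no global spin$^c$ structure on $E$ is needed, because local choices differ by gauge transformations.

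The space $\calM$ is compact. Indeed, the Weitzenb\"ock formula bounds $\|F_A^+\|_{L^2}$ uniformly. Since $c^2$ is fixed, it also bounds $\|F_A\|_{L^2}$. Hence solutions occur only over a compact subset of $\bar B$, and over that subset the usual compactness theorem applies.

For generic data, the reducible solutions lie over a submanifold of $\bar B$ of codimension $b^+(X)$, and the irreducible ones form a manifold of dimension $\dim B-j$. The perturbations on different sheets of $\bar B$ can be varied independently. By the Sard--Smale theorem we may therefore also assume that all fiber products of these manifolds over $B$, taken along distinct sheets, are transverse.

Define $\calM(\calO)$ to be the space of triples $\bigl(b,\Sigma,(z_s)_{s\in\Sigma}\bigr)$, where $b\in B$, the subset $\Sigma\subset\bar B_b$ belongs to $\calO$, and $z_s$ is a point of $\calM$ over $s$. This space is compact. The part of it where some $z_s$ is reducible has dimension at most
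\[
\dim B-j(r-1)-b^+(X)\leq\dim B-jr-2 .
\]
So if $\dim B\leq jr+1$, then $\calM(\calO)$ is a compact manifold of dimension $\dim B-jr$, with boundary lying over $\partial B$.

\begin{lem}\label{lem:class}
There is a unique class $\SWbb(\calO)\in H^{jr}(BG;\F)$ whose value on each bundle over a closed manifold of dimension $jr$ is $\#\calM(\calO)$ modulo $2$.
\end{lem}

\begin{proof}
The case $\dim B=jr+1$ shows that the count is independent of the data, and defines a homomorphism on the unoriented bordism group $\mathfrak N_{jr}(BG)$. The map $\mathfrak N_{jr}(BG)\to H_{jr}(BG;\F)$ is onto. Its kernel is generated by bundles over products $B'\times B''$ that are pulled back from $B'$, with $\dim B''>0$ \cite{CF}. For generic data pulled back from $B'$, the space $\calM(\calO)$ is empty, since $\dim B'<jr$. So the count factors through homology.
\end{proof}

\subsection{Cup products}

Suppose that $B$ is closed and connected, and that $c$ is fixed by the monodromy, with $[c]\in\calS$. Let $Z_c\subset B$ be the compact set over which \eqref{eq:SW} has a solution for $c$, and let $W_c\subset Z_c$ be the submanifold over which it has a reducible one.

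Over $B\setminus W_c$ the moduli space is a manifold, mapping properly with codimension $j$. It defines a class in $H^j(B\setminus W_c,B\setminus Z_c;\F)$. Since $W_c$ has codimension at least $j+2$, we have $H^i(B,B\setminus W_c;\F)=0$ for $i\leq j+1$. The class therefore extends uniquely to $H^j(B,B\setminus Z_c;\F)$. Denote its image in $H^j(B;\F)$ by $SW_c(E)$. Its value on a closed $j$-manifold mapping to $B$ is the usual mod $2$ families invariant of the pulled-back bundle.

\begin{lem}\label{lem:product}
Suppose that $\dim B=jr$, that $c_1,\dots,c_r$ are fixed by the monodromy, and that $\Sigma=\{[c_1],\dots,[c_r]\}$ belongs to $\calO$. Then the number of points of $\calM(\calO)$ belonging to $\Sigma$ is congruent modulo $2$ to
\[
\bigl\langle SW_{c_1}(E)\cup\dots\cup SW_{c_r}(E),[B]\bigr\rangle .
\]
\end{lem}

\begin{proof}
The cup product is supported on $Z_{c_1}\cap\dots\cap Z_{c_r}$. This set is finite and misses every $W_{c_i}$. Near each of its points the classes are dual to the moduli spaces, which meet transversally. So the product counts their intersections.
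\end{proof}

\section{Computing the invariant}\label{sec:compute}

In this section $E\to B$ is either a family $E_g$ of type I, or the restriction of a family $E'_g$ of type II to a finite-dimensional projective space. Its fiber is $X=M_g\#jS$, so $b^+(X)\geq j+2$.

\subsection{Removing the classes moved by the monodromy}

Call a class $c$ \emph{negligible} if there is a coordinate sphere $C$ with the following property: for $\epsilon=\pm1$, every monodromy transformation that sends $c$ to $\epsilon c$ also sends $[C]$ to $\epsilon[C]$.

\begin{lem}\label{lem:dichotomy}
If $c$ is not negligible, then it lies in $H^2(M_g;\Z)$ and is fixed by the monodromy.
\end{lem}

\begin{proof}
The monodromy preserves the intersection form and sends each $[C]$ to $\pm[C]$. So $c$ is negligible if $c\cdot C\neq0$ for some coordinate sphere $C$. By (F2), every other class lies in $H^2(M_g;\Z)$. In type I such a class is fixed. In type II the monodromy is generated by one involution, which reverses every $[C]$. A class that this involution does not fix is therefore negligible.
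\end{proof}

The following is a version for families of the adjunction argument of Kronheimer and Mrowka \cite{KM}.

\begin{lem}\label{lem:vanish}
Let $c$ be negligible, and let $\hat B_c$ be the union of the components of $\hat B$ through $c$ and $-c$. There are data on $\hat B_c$ for which \eqref{eq:SW} has no solutions.
\end{lem}

\begin{proof}
The space $\hat B_c$ is compact, because the monodromy is finite. Orient $C$ so that $c\cdot C\geq0$. Since $c$ is negligible, parallel transport orients $C$ over all of $\hat B_c$, in such a way that the involution of $\hat B_c$ reverses the orientation.

By (F2), there is a fiberwise metric which, near the boundary of the tubular neighborhood of $C$, is the product of an interval with the standard $S^1\times S^2$. Insert there a neck $[0,T]\times S^1\times S^2$. Pull back the oriented area form of the unit sphere $C$ to the tubular neighborhood and the neck. Since $[C]\neq0$ in real homology, this form extends to a closed $2$-form $\omega$ on the fiber, which is independent of $T$ outside the neck. Using a partition of unity and antisymmetrizing, we make $\omega$ depend smoothly on the point of $\hat B_c$ and change sign under the involution.

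Take $\mu=i\delta\omega^+$ with $\delta>0$ small, and suppose that $(A,\Phi)$ is a solution. The closed form $\Omega=iF_A+\delta\omega$ represents $2\pi c+\delta[\omega]$, and $\Omega^+=iq(\Phi)$. Let $s$ be the scalar curvature. The Weitzenb\"ock formula gives
\[
\|\Omega^+\|_{L^2}^2\leq\kappa\int\max\bigl(0,\ \kappa\delta|\omega|-s\bigr)^2
\]
for a universal constant $\kappa$. On the neck $s$ is a positive constant, so the integrand vanishes there once $\delta$ is small. Hence
\[
\|\Omega\|_{L^2}^2=2\|\Omega^+\|_{L^2}^2-[\Omega]^2
\]
is bounded independently of $T$ and of the point of $\hat B_c$.

On the other hand, the integral of $\Omega$ over each sphere $\{\mathrm{pt}\}\times S^2$ in the neck is at least $4\pi\delta$. By the Cauchy--Schwarz inequality, $\|\Omega\|_{L^2}^2$ is at least a positive constant times $\delta^2T$. So there are no solutions when $T$ is large.
\end{proof}

\subsection{Gluing result}

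We use the following case of the gluing formula of Baraglia and Konno.

\begin{thm}[{\cite[Theorem 1.1]{BK}}]\label{thm:BK}
Let $M$ and $N$ be simply-connected, with $b^+(M)\geq2$ and $b^+(N)=j\geq1$. Let $E$ be the fiberwise connected sum of oriented bundles $E_M$ and $E_N$, with fibers $M$ and $N$, over a closed $j$-manifold $B'$. Let $c_M$ and $c_N$ be characteristic classes on $M$ and $N$ that are fixed by the monodromy, with $d(c_M)=0$ and $c_N^2=\sigma(N)$. Then
\[
SW(E,c_M+c_N)\equiv SW(M,c_M)\cdot\bigl\langle w_j(H^+(E_N)),[B']\bigr\rangle\pmod2 .
\]
\end{thm}

Let $\Sigma_g\subset\calS$ be the set of $[c]$ such that $c$ is a non-zero element of $\calB(M_g)$ fixed by the monodromy. Here we regard $H^2(M_g;\Z)$ as a summand of $H^2(X;\Z)$. Note that a class in this summand has formal dimension $-j$ on $X$ exactly when it has formal dimension $0$ on $M_g$.

\begin{pro}\label{pro:count}
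Suppose that $E$ has structure group $G$ and that $\dim B=jr$. Then
\[
\langle\SWbb(\calO),[E]\rangle\equiv\#\{\Sigma\in\calO\mid\Sigma\subset\Sigma_g\}\cdot\bigl\langle(x_1\cdots x_j)^r,[B]\bigr\rangle\pmod 2 .
\]
\end{pro}

\begin{proof}
Start with a fiberwise metric and zero perturbation. Only finitely many components of $\hat B$ carry solutions. On those that belong to negligible classes, replace the data by the data of Lemma~\ref{lem:vanish}. Then perturb slightly to achieve transversality. By compactness, there are still no solutions for any negligible class.

By Lemma~\ref{lem:dichotomy}, the only sets $\Sigma$ that contribute consist of classes $[c]$ with $c\in H^2(M_g;\Z)$ fixed by the monodromy. Every class in $H_j(B;\F)$ is represented by a closed manifold. So Theorem~\ref{thm:BK} with $c_N=0$, together with (F1), gives
\[
SW_c(E)=SW(M_g,c)\,x_1\cdots x_j
\]
for such $c$. Now apply Lemma~\ref{lem:product}.
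\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(I)]
Fix a non-zero $b\in\calB(M)$. Choose an integer $\ell>0$ such that reduction modulo $\ell$ is injective on $\calB(M)$. In particular $b\not\equiv-b\pmod\ell$. Let $g$ range over large multiples of $\ell$. By Lemma~\ref{lem:knot}(i), the elements of $\calB(M_g)$ congruent to $b$ are exactly
\begin{equation}\label{eq:three}
b-2gF,\qquad b,\qquad b+2gF .
\end{equation}

The chosen diffeomorphism $M_g\#jS\cong X$ sends the reduction of $b$ to an element of the finite group $H^2(X;\Z/\ell)$. We restrict to an infinite set of $g$ for which this element is the same, and call it $\bar b$. Let $G\subset\Diff^+(X)$ be the stabilizer of $\bar b$. It is open and has finite index. The monodromy of $E_g$ is trivial on $H^2(M_g;\Z)$, so $E_g$ has structure group $G$.

Let $\calO_g$ be the collection of pairs $\{[c],[c']\}\subset\calS$ such that $c$ and $c'$ both reduce to $\bar b$, and $c-c'$ is $4g$ times a primitive class. This collection is $G$-invariant. Since $\bar b\neq-\bar b$, each element of $\calS$ has at most one representative that reduces to $\bar b$.

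Consider the three classes \eqref{eq:three} for $g'$. One pair of them differs by $4g'F$, and two pairs differ by $2g'F$. As $F$ is primitive, the number of members of $\calO_g$ contained in $\Sigma_{g'}$ is $1$ if $g'=g$, is $2$ if $g'=2g$, and is $0$ otherwise. The class $(x_1\cdots x_j)^2$ is non-zero on $(\RP^2)^j$. Proposition~\ref{pro:count} therefore gives
\[
\langle\SWbb(\calO_g),[E_{g'}]\rangle=\delta_{gg'} ,
\]
and the classes $[E_g]$ are linearly independent.

Now let $j=1$. A bundle over $S^2$ has trivial monodromy, and $H^1(S^2;\F)=0$. By Lemma~\ref{lem:product}, $\SWbb(\calO_g)$ vanishes on every such bundle. Hopf's exact sequence
\[
\pi_2(BG)\otimes\F\longrightarrow H_2(BG;\F)\longrightarrow H_2(\pi_0(G);\F)\longrightarrow0
\]
then shows that each $\SWbb(\calO_g)$ factors through $H_2(\pi_0(G);\F)$. So the images of the classes $[E_g]$ in this group are linearly independent.
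\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(II)]
Let $F$ and $F'=\tau F$ be the fiber classes of the two nuclei. They are linearly independent. The identification $H^2(M_g;\Z)\cong H^2(M;\Z)$ commutes with $\tau$. For large $g$, two applications of Lemma~\ref{lem:knot}(i) show that $\calB(M_g)$ consists of the pairwise distinct classes
\[
b+2g(\epsilon F+\epsilon'F'),\qquad b\in\calB(M),\quad\epsilon,\epsilon'\in\{-1,0,1\}.
\]
Such a class is fixed by $\tau$ exactly when $\tau b=b$ and $\epsilon=\epsilon'$. Hence the cardinality $r$ of $\Sigma_g$ does not depend on $g$. It is positive by Proposition~\ref{pro:involution}(ii).

Let $\calO_g$ be the $\Diff^+(X)$-orbit of the set $\Sigma_g$. Consider the largest divisibility of a non-zero difference $c-c'$ with $[c],[c']\in\Sigma_g$. This number depends only on the orbit. It is at least $4g$, as one sees from the classes $b\pm2g(F+F')$. We may therefore restrict to an infinite set of $g$ for which the orbits $\calO_g$ are distinct.

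Put $\theta_g=\SWbb(\calO_g)$. The only $r$-element subset of $\Sigma_{g'}$ is $\Sigma_{g'}$ itself, and it belongs to $\calO_g$ exactly when $g=g'$. Proposition~\ref{pro:count}, applied over $\RP^{jr}$, gives $\theta_g(E'_{g'})=\delta_{gg'}x^{jr}$.
\end{proof}

\section{Addenda}\label{sec:addenda}

\subsection{Why one spin$^c$ structure is not enough}\label{sec:single}

Let $X$ be a stabilization of an indefinite simply-connected $4$-manifold. By results of Wall (see \cite{Kon} for a statement), the $\Diff^+(X)$-orbit of a characteristic class is determined by its square and its divisibility. A class of formal dimension $-k$ has square $2\chi(X)+3\sigma(X)-4k$. Unless this number is zero, the divisibility is bounded, and there are only finitely many orbits.

Thus the classes $\SWbb(\calO)$ with $r=1$ span a finite-dimensional subspace of $H^k(B\Diff^+(X);\F)$ in every degree except possibly one. They cannot prove Theorem~\ref{thm:homology}. For the same reason they say nothing about finite generation of $\pi_0(\Diff(X_n))$ when $n$ is large.

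\subsection{Questions}

The last observation suggests that Theorem~\ref{thm:mcg} may identify the first finiteness property that fails.

\begin{ques}
Is $\pi_0(\Diff(\#nS^2\times S^2))$ finitely generated for large $n$? Is it finitely presented for some large odd $n$?
\end{ques}

All our families rely on an $S^2\times S^2$ summand, which makes knot surgery trivial.

\begin{ques}
Is $B\Diff(M)$ of finite type when $M$ is the $K3$ surface, or another simply-connected minimal complex surface with $b^+(M)>1$?
\end{ques}

\end{document}
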